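\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\def\E{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Universality for spanning trees in random regular\\ graphs and hypergraphs of constant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cG(n,r,s)$ be chosen uniformly from the $r$-regular $s$-uniform hypergraphs on $n$ vertices. We show that there is an absolute constant $C$ such that, for fixed $s,\Delta\geq 2$ and fixed $r\geq C^s\Delta^2$, with probability tending to 1 this hypergraph contains every $s$-uniform tree on $n$ vertices with maximum degree at most $\Delta$. The case $s=2$ answers, for random regular graphs, a question of Alon, Krivelevich and Sudakov (2007). Earlier results on this question needed the degree to grow with $n$.

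We also obtain an asymptotic formula for the number of copies of each tree, which holds for all of the trees at once. The proof applies small subgraph conditioning to exponentially many random variables simultaneously.
\end{abstract}

\section{Introduction}\label{s:intro}

A hypergraph is $s$-\emph{uniform} if all of its edges have size $s$, and is $r$-\emph{regular} if each vertex lies in exactly $r$ edges. Its \emph{incidence graph} is the bipartite graph which joins each edge to the vertices that it contains. We write $\cG(n,r,s)$ for a uniformly random simple $r$-regular $s$-uniform hypergraph with vertex set $[n]=\{1,\ldots,n\}$. Thus $\cG(n,r,2)$ is the usual random $r$-regular graph.

An $s$-uniform hypergraph $T$ is a \emph{tree} if its incidence graph $I(T)$ is a tree. A tree on $n$ vertices has $t=(n-1)/(s-1)$ edges. Let $\cT=\cT(n,\Delta,s)$ be the set of $s$-uniform trees on $[n]$ with maximum degree at most $\Delta$. A hypergraph on $n$ vertices is $\cT$-\emph{universal} if it contains a copy of every member of $\cT$. All such copies are spanning.

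Throughout, $r$, $s$ and $\Delta$ are fixed and $n\to\infty$ along the set
\[ \mathcal{I}_{r,s}=\{ n \,:\, s\mid rn \ \text{ and }\ (s-1)\mid (n-1)\}. \]
An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to 1.

For graphs, the study of tree universality in sparse expanders goes back to Friedman and Pippenger~\cite{FP}, who embedded all bounded degree trees of small linear size. An $(n,r,\lambda)$-\emph{graph} is an $r$-regular graph on $n$ vertices whose nontrivial eigenvalues have modulus at most $\lambda$. Alon, Krivelevich and Sudakov~\cite{AKS} proved that such a graph contains all trees with maximum degree at most $\Delta$ and at most $(1-\varepsilon)n$ vertices, once $r/\lambda$ exceeds a constant depending on $\Delta$ and $\varepsilon$. They raised the following question.
\begin{quote}
Given $\Delta$, does a sufficiently large constant lower bound on $r/\lambda$ force an $(n,r,\lambda)$-graph to be $\cT(n,\Delta,2)$-universal?
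\end{quote}
By Friedman's theorem~\cite{friedman}, random regular graphs of large constant degree satisfy the hypothesis a.a.s., and they are the basic test case. To our knowledge the question has remained open for them, even if one asks only for a single, arbitrarily prescribed, sequence of trees. We settle this case, together with its analogue for hypergraphs.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $s\geq 2$, $\Delta\geq 2$ and $r\geq C^s\Delta^2$ be fixed integers. Then, as $n\to\infty$ along $\mathcal{I}_{r,s}$,
\[ \Pr\big(\,\cG(n,r,s) \text{ is $\cT(n,\Delta,s)$-universal}\,\big)\longrightarrow 1. \]
In particular, a random regular graph of fixed degree $r\geq C^2\Delta^2$ a.a.s.\ contains every tree on $n$ vertices with maximum degree at most $\Delta$.
\end{thm}

Our proof gives $C=10^{16}$, and we have not tried to improve this. We also count the copies. Every tree in $\cT$ appears the expected number of times, up to an explicit correction which is determined by the short cycles of $\cG(n,r,s)$. This is Theorem~\ref{count}, which is stated once the necessary parameters have been defined.

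The lower bound on $r$ must be exponential in $s$. Indeed, the expected number of loose Hamilton paths has the same exponential growth rate as that of loose Hamilton cycles, and this rate is negative below a threshold of roughly $e^{s-1}/(s-1)$; see~\cite{AGIR}. The bound must also be superlinear in $\Delta$. When $s=2$, some tree in $\cT$ has a dominating set of size $\lceil n/(\Delta-1)\rceil$, while for large $r$ the domination number of $\cG(n,r,2)$ is a.a.s.\ about $n\ln r/r$; see~\cite{AW}. So for graphs the least sufficient degree lies between $(1-o(1))\Delta\ln\Delta$ and $O(\Delta^2)$.

\subsection{Related results}\label{s:related}

Montgomery~\cite{montgomery} proved that the binomial random graph with edge probability $C_\Delta\ln n/n$ is a.a.s.\ $\cT(n,\Delta,2)$-universal. Together with the embedding theorems of Kim and Vu~\cite{KV} and of Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS}, this gives universality of random $r$-regular graphs when $\ln n\ll r\ll n$. We know of no earlier result for smaller $r$. Comparison with the binomial model cannot go below logarithmic degree, because of isolated vertices.

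For general $(n,r,\lambda)$-graphs, Han and Yang~\cite{HY} proved universality when $r/\lambda$ is at least $\Delta^{O(\sqrt{\ln n})}$. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} reduced this to $O(\ln^3 n)$. A constant ratio is known to suffice for trees with linearly many leaves~\cite{PS} and for Hamilton cycles~\cite{DMMPS}. We do not answer the question of~\cite{AKS} for all $(n,r,\lambda)$-graphs, and we do not treat degrees which grow with $n$.

The small subgraph conditioning method was introduced by Robinson and Wormald \cite{RW92,RW94} and developed by Janson~\cite{janson}. In $\cG(n,r,s)$ it has been applied to perfect matchings~\cite{CFMR}, to loose Hamilton cycles~\cite{AGIR}, to the existence of some spanning tree~\cite{GIL} and to unions of perfect matchings~\cite{FPG}. Our starting point is the work of Altman, Greenhill, Isaev and Ramadurai~\cite{AGIR}. We follow their plan of counting copies in the configuration model, finding the effect of short cycles with a generating function, and matching this effect with the second moment.

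In~\cite{AGIR} the second moment is evaluated by Laplace summation over four overlap parameters. The overlap of two copies of an arbitrary tree has no such description, so we use an orthogonal expansion instead. Expansions of spanning subgraph counts were used by Janson~\cite{janson94} in denser random graphs. Harmonic polynomials on perfect matchings, which underlie Section~\ref{s:framework}, were studied by Filmus and Lindzey~\cite{FL}; we prove the facts that we need. Lemma~\ref{spread} is a spread estimate of the kind used in~\cite{riordan,FKNP}.

\section{Main ideas}\label{s:ideas}

From now on, $s,\Delta\geq 2$ and $r\geq C^s\Delta^2$, where $C=10^{16}$. We write $(x)_k$ for the falling factorial and $\|Z\|=(\E Z^2)^{1/2}$. Put
\[ N=rn,\qquad M=N/s,\qquad u=st,\qquad D=(r-1)(s-1),\qquad \theta=2\Delta/r. \]
Here $u$ is the number of edges of $I(T)$ for each $T\in\cT$. Note that $u\leq 2n\leq N/4$.

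We use the configuration model in its bipartite form. Take $N$ \emph{points}, divided into $n$ \emph{cells} of size $r$, and $N$ \emph{slots}, divided into $M$ \emph{boxes} of size $s$. Points and slots are called \emph{elements}, and cells and boxes are called \emph{nodes}. A \emph{pair} consists of a point and a slot, and a $k$-\emph{matching} is a set of $k$ disjoint pairs. For a matching $H$, let $\supp H$ be the set of its elements. Let $B(H)$ be the bipartite multigraph, on the nodes touched by $H$, which has one edge for each pair of $H$.

Let $\cF$ be a uniformly random $N$-matching. It contains a given $k$-matching with probability $1/(N)_k$. Regarding cells as vertices and boxes as edges, we obtain an $r$-regular $s$-uniform multihypergraph with incidence graph $B(\cF)$. Each simple hypergraph arises from exactly $M!\,(s!)^M(r!)^n$ matchings. So conditioning on simplicity produces $\cG(n,r,s)$.

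For $\ell\geq 1$, let $X_\ell$ be the number of cycles of length $2\ell$ in $B(\cF)$, where two parallel edges form a cycle of length 2. The number of $2\ell$-matchings $H$ for which $B(H)$ is a cycle equals
\begin{equation}\label{lambda}
\frac{(n)_\ell\,(M)_\ell\,(rsD)^\ell}{2\ell}=\big(\lambda_\ell+O(1/n)\big)N^{2\ell},
\qquad\text{where }\ \lambda_\ell=\frac{D^\ell}{2\ell}.
\end{equation}
Call $H$ \emph{leafless} if $B(H)$ has no node of degree 1. A leafless $k$-matching touches at most $k$ nodes, with equality only when $B(H)$ is a disjoint union of cycles. Hence, for fixed $k$,
\begin{equation}\label{excess}
\text{only $O(n^{k-1})$ leafless $k$-matchings are not disjoint unions of cycles.}
\end{equation}

\begin{lemma}\label{moments}
Consider a probability measure on $N$-matchings and bounded numbers $c_\ell$. Suppose that, for each fixed $k$, every $k$-matching $H$ is present with probability $O(N^{-k})$. Suppose also that this probability is $(c_{\ell_1}\cdots c_{\ell_j}+o(1))N^{-k}$ when $B(H)$ is a disjoint union of cycles of lengths $2\ell_1,\ldots,2\ell_j$. Then, for fixed $m_1,\ldots,m_K$, the expectation of $\prod_{\ell\leq K}(X_\ell)_{m_\ell}$ is $\prod_{\ell\leq K}(\lambda_\ell c_\ell)^{m_\ell}+o(1)$.
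\end{lemma}

\begin{proof}
The product counts sequences of distinct cycles. By (\ref{lambda}), the sequences of node-disjoint cycles give the main term. The union of any other sequence is leafless and has a node of degree at least 3. By (\ref{excess}), these sequences contribute $O(1/n)$.
\end{proof}

Taking $c_\ell=1$, we recover the standard fact that the $X_\ell$ are asymptotically independent Poisson variables with means $\lambda_\ell$. If $X_1=X_2=0$ then $\cF$ is simple, so
\begin{equation}\label{simple}
\liminf_{n\to\infty}\,\Pr(\cF\text{ is simple})\geq e^{-\lambda_1-\lambda_2}>0.
\end{equation}

\subsection{Expected value and the planted model}\label{s:expected}

Let $T\in\cT$, and write $d(v)$ for the degree of a vertex $v$ of $T$. A \emph{placement} of $T$ consists of
\begin{itemize}
\item a bijection from the vertices of $T$ to the cells,
\item an injection from the edges of $T$ to the boxes, and
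\item for each vertex and each edge of $T$, an injection from its incidences to the elements of the node assigned to it.
\end{itemize}
Every incidence then receives a point and a slot, so the placement determines a $u$-matching $A$ with $B(A)\cong I(T)$. Let $Y_T$ be the number of placements whose matching is contained in $\cF$. When $\cF$ is simple, $Y_T$ is the number of \emph{embeddings} of $T$, that is, of permutations of $[n]$ which send every edge of $T$ to an edge of the hypergraph. Counting placements gives
\begin{equation}\label{mu}
\mu_T:=\E Y_T=\frac{n!\,(M)_t\,(s!)^t}{(N)_u}\prod_{v}(r)_{d(v)}.
\end{equation}

Put $L_T=Y_T/\mu_T$. In the \emph{planted model} we take the matching $A$ of a uniformly random placement of $T$, and extend it uniformly to an $N$-matching. This model has density $L_T$ with respect to $\cF$. Writing $\one_H$ for the indicator of $H\subseteq\cF$, the probability that the planted model contains $H$ is therefore
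\[ p_T(H):=\E(L_T\one_H). \]

\subsection{Small subgraph conditioning for many variables}\label{s:ssc}

The set $\cT$ contains exponentially many isomorphism classes, and a second moment bound is far too weak for a union bound over them. We use the following form of small subgraph conditioning. Conditions (A1)--(A4) are uniform versions of the conditions in~\cite[Theorem 1]{janson}, and condition (A5) takes the place of the union bound.

\begin{thm}\label{ssc}
For each $n$, let $(L_T)_{T\in\cT}$ be a finite family of nonnegative random variables with mean $1$, let $X_1,X_2,\ldots$ be nonnegative integer random variables on the same space, and let $\delta_\ell(T)$ be real numbers. Let $\lambda_\ell>0$ and $\eta_\ell\in(0,\frac12]$ be constants. Assume that the following hold as $n\to\infty$, uniformly in $T$.
\begin{enumerate}
\item[\emph{(A1)}] $\E\prod_{\ell\leq K}(X_\ell)_{m_\ell}=\prod_{\ell\leq K}\lambda_\ell^{m_\ell}+o(1)$ for all fixed $m_1,\ldots,m_K$.
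\item[\emph{(A2)}] $\E\big(L_T\prod_{\ell\leq K}(X_\ell)_{m_\ell}\big)=\prod_{\ell\leq K}\big(\lambda_\ell(1+\delta_\ell(T))\big)^{m_\ell}+o(1)$ for all fixed $m_1,\ldots,m_K$.
\item[\emph{(A3)}] $|\delta_\ell(T)|\leq\eta_\ell$ and $\lambda_\ell\eta_\ell^2\leq 4^{-\ell}$ for all $\ell$.
\item[\emph{(A4)}] $\E L_T^2\leq\exp\big(\sum_{\ell\geq1}\lambda_\ell\,\delta_\ell(T)^2\big)+o(1)$.
\item[\emph{(A5)}] There are finite sets $\cS_k$, each of size bounded independently of $n$, random variables $Z_\tau$ which do not depend on $T$, and numbers $\alpha_T(\tau)\in[0,1]$, such that
\[ L_T=1+\sum_{k\geq1}\sum_{\tau\in\cS_k}\alpha_T(\tau)Z_\tau
\qquad\text{and}\qquad \sum_{\tau\in\cS_k}\|Z_\tau\|\leq 2^{-k}\ \text{ for all $k$}. \]
\end{enumerate}
Define
\begin{equation}\label{W}
W_K(T)=\prod_{\ell=1}^K\big(1+\delta_\ell(T)\big)^{X_\ell}e^{-\lambda_\ell\delta_\ell(T)}.
\end{equation}
Then for each $\varepsilon\in(0,1)$ there is $K_0$ such that, for every fixed $K\geq K_0$ and all large $n$,
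\[ \Pr\big(\,|L_T/W_K(T)-1|\leq\varepsilon\ \text{ for all } T\in\cT\,\big)\geq 1-\varepsilon. \]
\end{thm}

The proof is in Appendix~\ref{s:appendix}. In our application, (A1) holds by Lemma~\ref{moments}.

Condition (A5) rests on two observations. We expand $L_T$ orthogonally by polynomial degree in the indicators of pairs. First, the symmetry of the regular model removes every term indexed by a matching with a leaf, and the remaining terms of degree $k$ have norm exponentially small in $k$. Second, the part of degree $k$ depends on $T$ only through the densities of forests with $O(k)$ edges, and there are only $e^{O(k)}$ such forests up to isomorphism. When $r$ is large, the first exponential outweighs the second.

\subsection{Outline of the remaining sections}

Section~\ref{s:framework} sets up the orthogonal expansion. In Section~\ref{s:cycles} we find the numbers $\delta_\ell(T)$ and verify (A2) and (A3). Conditions (A5) and (A4) are established in Section~\ref{s:second}, and the main results are deduced in Section~\ref{s:proof}.

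\section{Terminology and the orthogonal expansion}\label{s:framework}

Let $1\leq k\leq u$. A $k$-\emph{tuple} is a sequence $(x_1,\ldots,x_k,y_1,\ldots,y_k)$ of distinct points $x_i$ and distinct slots $y_i$. It has $2k$ coordinates and represents the matching $\{x_1y_1,\ldots,x_ky_k\}$. We identify functions on $k$-matchings with functions on $k$-tuples which are unchanged by permuting the pairs.

A function on $k$-tuples is \emph{degenerate} if it is a sum of functions, each of which ignores at least one coordinate. It is \emph{harmonic} if it is orthogonal to all degenerate functions, with respect to counting measure. Orthogonal projection onto the degenerate functions commutes with permutations of the pairs. Hence every function on $k$-matchings is the sum of a harmonic and a degenerate function on $k$-matchings.

For a function $h$ on $k$-matchings, put $f_h=\sum_H h(H)\one_H$. Define
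\[ \cV_k=\operatorname{span}\{\one_H : |H|\leq k\},\qquad
\cH_k=\{f_h : h\text{ is a harmonic function on $k$-matchings}\}, \]
and let $\cV_0$ consist of the constants.

\begin{lemma}\label{condition}
Let $A$ be a matching with $|A|\leq u$. As a function of the $k$-matching $H$, the probability $\Pr(H\subseteq\cF\mid A\subseteq\cF)$ differs by a degenerate function from
\[ w_A(H)=\one[\supp H\subseteq\supp A]\sum_{J\subseteq H\cap A}\frac{1}{(N-|A|)_{k-|J|}}. \]
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator of $\supp A$. The probability is zero unless each pair of $H$ either belongs to $A$ or avoids $\supp A$. So it equals
\[ \sum_{J\subseteq[k]}\frac{1}{(N-|A|)_{k-|J|}}\prod_{i\in J}\one[x_iy_i\in A]\prod_{i\notin J}(1-\chi(x_i))(1-\chi(y_i)). \]
Expand the last product. Every resulting term ignores a coordinate, except for the term containing $\prod_{i\notin J}\chi(x_i)\chi(y_i)$. These exceptional terms sum to $w_A(H)$.
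\end{proof}

\begin{lemma}\label{orthogonal}
For $1\leq k\leq u$, the space $\cV_k$ is the orthogonal direct sum of $\cV_{k-1}$ and $\cH_k$. Moreover, if $h$ is a harmonic function on $k$-matchings then
\begin{equation}\label{lower}
\|f_h\|^2\geq\frac{1}{(N)_k}\sum_H h(H)^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $\one_H$ in terms of a tuple and sum over all allowed values of $y_i$, with the other coordinates fixed. Since $x_i$ has exactly one partner in $\cF$, the result is the indicator of the other $k-1$ pairs. The same holds for a sum over $x_i$. Therefore $f_g\in\cV_{k-1}$ whenever $g$ is degenerate, and $\cV_k=\cV_{k-1}+\cH_k$.

Let $h$ be harmonic and $|A|\leq k$. By Lemma~\ref{condition},
\[ \E(f_h\one_A)=\frac{1}{(N)_{|A|}}\sum_H h(H)\,w_A(H). \]
If $|A|<k$ then $w_A=0$, which proves orthogonality. If $|A|=k$ then $w_A(H)$ vanishes unless $H$ and $A$ have the same support. Multiplying by $h(A)$ and summing over $A$ gives
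\[ \|f_h\|^2=\frac1{(N)_k}\sum_{S}\sum_{J}\frac{1}{(N-k)_{k-|J|}}\bigg(\sum_{H\supseteq J,\ \supp H=S}h(H)\bigg)^2, \]
where $S$ runs over supports of $k$-matchings and $J$ over matchings with at most $k$ pairs. All terms are nonnegative, and those with $|J|=k$ give (\ref{lower}).
\end{proof}

By (\ref{lower}), the map $h\mapsto f_h$ is injective on harmonic functions on $k$-matchings. So for every function $g$ on $k$-matchings there is a unique $\Lambda_k(g)\in\cH_k$ such that
\[ \E\big(\Lambda_k(g)f_h\big)=\sum_H g(H)h(H)\qquad\text{for all harmonic $h$}. \]
The map $\Lambda_k$ is linear and vanishes on degenerate functions. Taking $f_h=\Lambda_k(g)$, and applying the Cauchy--Schwarz inequality and (\ref{lower}), we find that
\begin{equation}\label{CS}
\|\Lambda_k(g)\|^2\leq N^k\sum_H g(H)^2.
\end{equation}
Now $L_T\in\cV_u$ and $\E(L_Tf_h)=\sum_H p_T(H)h(H)$. Hence Lemma~\ref{orthogonal} gives the orthogonal expansion
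\begin{equation}\label{expansion}
L_T=1+\sum_{k=1}^u L_{T,k},\qquad\text{where }\ L_{T,k}=\Lambda_k(p_T).
\end{equation}

\subsection{Removing the leaves}

The \emph{shape} of a tuple is the partition of its $2k$ coordinates according to the nodes in which they lie. A function on $k$-matchings is \emph{invariant} if it depends only on the shape. For example, $p_T$ is invariant. We extend an invariant function by zero to those partitions which are not the shape of any tuple.

For $I\subseteq[2k]$, let $H^I$ be the partition obtained from the shape of (a tuple representing) $H$ by moving each coordinate in $I$ into a block of its own. For invariant $g$, define
\begin{equation}\label{tilde}
\widetilde g(H)=\sum_{I\subseteq[2k]}(-1)^{|I|}\,g(H^I).
\end{equation}
This does not depend on the order of the pairs of $H$.

\begin{lemma}\label{leaves}
If $g$ is an invariant function on $k$-matchings then
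\[ \|\Lambda_k(g)\|^2\leq N^k\sum_{H\ \mathrm{leafless}}\widetilde g(H)^2. \]
\end{lemma}

\begin{proof}
If $i\in I$ then $g(H^I)$ ignores the $i$th coordinate. So $g-\widetilde g$ is degenerate and $\Lambda_k(g)=\Lambda_k(\widetilde g)$. If $H$ is not leafless then some coordinate $i$ is already alone in its block. In this case the terms for $I$ and $I\cup\{i\}$ in (\ref{tilde}) cancel for each $I\not\ni i$, and $\widetilde g(H)=0$. Now apply (\ref{CS}) to $\widetilde g$.
\end{proof}

\section{Short cycles in the planted model}\label{s:cycles}

A \emph{directed path of length $m\geq0$} in $T$ is a path $v_0e_1v_1\cdots e_mv_m$ in $I(T)$, read from the vertex $v_0$ to the vertex $v_m$. Define
\begin{equation}\label{psi}
\psi_m(T)=\frac{1}{(N-u)D^m}\sum\big(r-d(v_0)\big),\qquad \Psi_T(x)=\sum_{m\geq0}\psi_m(T)\,x^m,
\end{equation}
where the first sum is over the directed paths of length $m$. Note that $\psi_0(T)=1$. Define $\delta_\ell(T)$ by the identity of formal power series
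\begin{equation}\label{delta}
\sum_{\ell\geq1}\frac{\delta_\ell(T)}{\ell}\,x^\ell=-\ln\Psi_T(x).
\end{equation}

The numbers $\psi_m(T)$ describe a random walk. Place $T$, and enter it through a uniformly random point among the $N-u$ unused points. At each vertex, choose uniformly one of the $r-1$ points other than the point of arrival. Stop if this point is unused. Otherwise, move along the corresponding edge to one of its other $s-1$ vertices, chosen uniformly. Then $\psi_m(T)$ is the probability that the walk crosses at least $m$ edges. In particular,
\begin{equation}\label{psibound}
0\leq\psi_m(T)\leq\big(\Delta/(r-1)\big)^m\leq\theta^m.
\end{equation}

For a $k$-matching $H$, put $\kappa_T(H)=N^kp_T(H)$. In the next lemma the size of $H$ is fixed, and the implied constants are uniform in $T$.

\begin{lemma}\label{local}
The following statements hold.
\begin{itemize}
\item[\emph{(a)}] $\kappa_T(H)=O(1)$.
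\item[\emph{(b)}] If $H$ is the union of node-disjoint matchings $H'$ and $H''$ then $\kappa_T(H)=\kappa_T(H')\kappa_T(H'')+O(1/n)$.
\item[\emph{(c)}] If $B(H)$ is a forest then $\kappa_T(H)=1+O(1/n)$.
\item[\emph{(d)}] If $B(H)$ is a cycle of length $2\ell$ then $\kappa_T(H)=1+\delta_\ell(T)+O(1/n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A$ be the matching of a random placement. For $J\subseteq H$, let $E_J$ be the event that $J\subseteq A$ and that $A$ uses no element of $H\setminus J$. Then
\[ p_T(H)=\sum_{J\subseteq H}\frac{\Pr(E_J)}{(N-u)_{k-|J|}}. \]
The graph $B(A)$ is a tree, and $A$ uses all slots of each box that it touches. So we need only consider \emph{admissible} $J$: those for which $B(J)$ is a forest, and no box is touched by both $J$ and $H\setminus J$.

Fix such a $J$. Suppose that $H$ touches $b$ cells, $J$ touches $a_1$ boxes and $H\setminus J$ touches $a_0$ boxes. Let $\Gamma$ be the forest with edge set $J$ on these $b$ cells and $a_1$ boxes. Summing over the preimages of the nodes of $\Gamma$ under the placement gives
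\begin{equation}\label{EJ}
\Pr(E_J)=\frac{(M-t)_{a_0}}{(M-a_1)_{a_0}}\cdot\frac{1}{(n)_b\,(M)_{a_1}}\sum_\sigma\prod_{z\in V(\Gamma)}\omega_z(\sigma).
\end{equation}
Here $\sigma$ runs over the injective homomorphisms $\Gamma\to I(T)$ which send cells to vertices and boxes to edges. The factor $\omega_z(\sigma)\in[0,1]$ is the probability that the injection into the node $z$ behaves as required, and it depends on $\sigma$ only through the degree of $\sigma(z)$. The first factor in (\ref{EJ}) is the probability that the other $a_0$ boxes are unused. It equals $\beta^{a_0}+O(1/n)$, where $\beta=1-u/N\geq\frac34$.

For a component $Q$ of $\Gamma$, with $e(Q)$ edges, let $E_Q$ be the event that $A$ contains the pairs of $Q$ and avoids the other points of $H$ in the cells of $Q$. Its probability is given by the analogue of (\ref{EJ}) without the first factor. As $I(T)$ has bounded degree, $Q$ has $O(n)$ images in $I(T)$, and each of them meets $O(1)$ images of any other component. Hence $\Pr(E_Q)=O(N^{-e(Q)})$, and
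\begin{equation}\label{product}
\kappa_T(H)=\sum_{J\ \mathrm{admissible}}\beta^{\,a_0-|H\setminus J|}\prod_Q N^{e(Q)}\Pr(E_Q)+O(1/n).
\end{equation}
This proves (a) and (b).

For (c), let $xy\in H$ be a pair such that $y$ is the only element of $H$ in its node. (We allow $y$ to be a point or a slot.) Put $H'=H\setminus\{xy\}$. Summing $p_T(H'\cup\{xy'\})$ over the possible partners $y'$ of $x$ gives $p_T(H')$. By invariance, $N-O(1)$ of these terms equal $p_T(H)$, and by (a) the others are $O(N^{-k})$. So $\kappa_T(H)=\kappa_T(H')+O(1/n)$, and (c) follows by induction.

Now let $B(H)$ be a cycle of length $2\ell$. An admissible $J$ is obtained by deleting a nonempty set of $a_0$ boxes from the cycle. Then $|H\setminus J|=2a_0$, and $\Gamma$ consists of $a_0$ paths. Consider one such path $Q$, with $m\geq0$ boxes. The factor $\omega_z$ equals $1/(s(s-1))$ at a box and $1/(r(r-1))$ at an interior cell. At an end cell which corresponds to the vertex $v$, it equals $(r-d(v))/(r(r-1))$ if $m\geq1$, and $(r-d(v))_2/(r(r-1))$ if $m=0$. Therefore, summing over directed paths of length $m$,
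\[ \frac{N^{2m}\Pr(E_Q)}{\beta}=\sum\frac{r-d(v_0)}{(N-u)D^m}\cdot\frac{r-d(v_m)-\one[m=0]}{r-1}+O(1/n). \]
The sum is the probability that the walk crosses exactly $m$ edges, namely $\psi_m(T)-\psi_{m+1}(T)$. Let
\[ \Phi(x)=\sum_{m\geq0}\big(\psi_m(T)-\psi_{m+1}(T)\big)x^{m+1}=1-(1-x)\Psi_T(x). \]
The terms of (\ref{product}) with a given value of $a_0$ contribute $\frac{\ell}{a_0}[x^\ell]\,\Phi(x)^{a_0}+O(1/n)$. Indeed, there are $\ell$ positions at which a distinguished path can start, and $a_0$ choices for the distinguished path. Summing over $a_0$ and using (\ref{delta}), we obtain
\[ \kappa_T(H)=-\ell\,[x^\ell]\ln\big((1-x)\Psi_T(x)\big)+O(1/n)=1+\delta_\ell(T)+O(1/n). \qedhere \]
\end{proof}

\subsection{Conditions (A2) and (A3)}

\begin{cor}\label{A2A3}
Conditions \emph{(A2)} and \emph{(A3)} hold with $\eta_\ell=(2\theta)^\ell$.
\end{cor}

\begin{proof}
By (\ref{psibound}), the coefficients of $\ln\Psi_T(x)$ are bounded in modulus by those of
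\[ -\ln\Big(1-\frac{\theta x}{1-\theta x}\Big)=\ln(1-\theta x)-\ln(1-2\theta x). \]
Hence $|\delta_\ell(T)|\leq(2\theta)^\ell\leq\frac12$. Also $\lambda_\ell\eta_\ell^2\leq(16s\Delta^2/r)^\ell\leq4^{-\ell}$, which gives (A3). Condition (A2) follows by applying Lemma~\ref{moments} to the planted model, using parts (a), (b) and (d) of Lemma~\ref{local}.
\end{proof}

\section{Second moment estimates}\label{s:second}

The first three lemmas of this section contain no asymptotic error terms, and hold for all $1\leq k\leq u$. Write $a(H)$ for the number of boxes touched by $H$, and put
\[ \gamma=e\,2^{s-1}r\theta^2=e\,2^{s+1}\Delta^2/r. \]
Our assumption on $r$ implies that $\gamma^{1/s}\leq5/C$. In particular $\gamma\leq\frac12$.

\begin{lemma}\label{small}
If $g$ is an invariant function on $k$-matchings with $|g(H)|\leq N^{-k}\theta^{a(H)}$ for all $H$, then $\|\Lambda_k(g)\|\leq 11^k\gamma^{k/(2s)}$.
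\end{lemma}

\begin{proof}
We first count the leafless $k$-matchings with $a(H)=a$. There are none unless $k/s\leq a\leq k/2$. Put $y=\sqrt{k/(2n)}$, and note that $y\leq1$ since $k\leq u\leq2n$. No cell contains exactly one point of $H$, so the number of choices for the set of points is at most
\[ [x^k]\big((1+x)^r-rx\big)^n\leq(r/y)^k(e^y-y)^n\leq(r/y)^ke^{ny^2}=(2er^2n/k)^{k/2}. \]
The number of choices for the set of slots is at most $\binom Ma2^{sa}\leq(e\,2^sN/k)^a$, since $sa\geq k$. There are at most $k^k$ ways to match the points to the slots. The product of these three bounds is
\[ N^k(4e)^{k/2}\,y^{k-2a}\,(e\,2^{s-1}r)^a\leq N^k(4e)^{k/2}(e\,2^{s-1}r)^a. \]

Passing from $H$ to $H^I$ cannot decrease the number of boxes, and $\theta\leq1$. So (\ref{tilde}) gives $|\widetilde g(H)|\leq4^kN^{-k}\theta^{a(H)}$. By Lemma~\ref{leaves},
\[ \|\Lambda_k(g)\|^2\leq16^k(4e)^{k/2}\sum_{a\geq k/s}\gamma^a\leq2\cdot53^k\,\gamma^{k/s}\leq121^k\gamma^{k/s}. \qedhere \]
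\end{proof}

The function $p_T$ is too large for Lemma~\ref{small} to apply, so we first modify it. Let $A$ be the matching of a random placement of $T$. Averaging Lemma~\ref{condition} over $A$ shows that $p_T$ differs by a degenerate function from
\begin{equation}\label{q}
q_T(H)=\sum_{J\subseteq H}\frac{\Pr(J\subseteq A\ \text{ and }\ \supp H\subseteq\supp A)}{(N-u)_{k-|J|}}.
\end{equation}
Hence $L_{T,k}=\Lambda_k(q_T)$.

Given $J\subseteq H$, form the graph with edge set $J$ on all of the nodes touched by $H$. Label each node as a cell or a box, and record the number of elements of $H\setminus J$ which it contains. The isomorphism class $\tau$ of this labelled graph is the \emph{type} of $(H,J)$. It determines $j(\tau)=|J|$ and $a(\tau)=a(H)$. By symmetry, the probability in (\ref{q}) depends only on $T$ and $\tau$, and we denote it by $\rho_T(\tau)$. It is zero unless $\tau$ is a forest.

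Let $\cS_k$ be the set of types of pairs $(H,J)$ with $|H|=k$ which are forests. Then
\begin{equation}\label{types}
|\cS_k|\leq13^{4k}.
\end{equation}
To see this, represent each element of $H\setminus J$ by a pendant edge leading to a new node of a third kind. This encodes $\tau$ as a forest with three kinds of nodes, at most $2k$ edges and no isolated node. So it has $m\leq4k$ nodes. Joining a new root to one node of each component gives a rooted tree with $m$ edges, and there are at most $4^m$ such trees up to isomorphism. Thus $|\cS_k|\leq\sum_{m\leq4k}12^m\leq13^{4k}$.

\begin{lemma}\label{spread}
For all $T\in\cT$ and $\tau\in\cS_k$,
\[ \rho_T(\tau)\leq\overline\rho(\tau):=(2e^2)^kN^{-j(\tau)}\theta^{a(\tau)}. \]
\end{lemma}

\begin{proof}
Let $(H,J)$ have type $\tau$. Write $j=j(\tau)$ and $a=a(\tau)$, and suppose that $H$ touches $b$ cells. Then $a,b\leq k$, and the forest $\tau$ has $a+b-j$ components. Let the node $z$ contain $j_z$ elements of $J$ and $i_z$ elements of $H\setminus J$.

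If the event in (\ref{q}) occurs, then the inverse of the placement restricts to an injective homomorphism $\sigma$ from $\tau$ to $I(T)$. A given $\sigma$ is this restriction with probability
\[ \frac{1}{(n)_b\,(M)_a}\leq\frac{e^{2k}}{n^bM^a}. \]
Condition on $\sigma$. The injections into different nodes are independent. At a box $z$, the injection is as required with probability $1/(s)_{j_z}$. At a cell $z$ with $\sigma(z)=v$, the probability is $(d(v)-j_z)_{i_z}/(r)_{j_z+i_z}$. This is zero unless $j_z+i_z\leq\Delta\leq r/2$. So the cells together contribute at most $\Delta^{k-j}(2/r)^k$.

It remains to count the maps $\sigma$. A component which is an isolated box has $t\leq n/(s-1)$ possible images. Root every other component at a cell, which has at most $n$ images, and work outwards. Given the image of its parent, a box $z$ has at most $\Delta$ images, and then its children have at most $(s-1)_{j_z-1}$ joint images. Now $(s-1)_{j_z-1}/(s)_{j_z}=1/s$. Hence the number of maps $\sigma$, multiplied by the contributions of the boxes, is at most $n^{a+b-j}(\Delta/(s-1))^a$. Altogether,
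\begin{align*}
\rho_T(\tau)&\leq\frac{e^{2k}}{n^bM^a}\,n^{a+b-j}\Big(\frac{\Delta}{s-1}\Big)^a\Delta^{k-j}\Big(\frac2r\Big)^k\\
&=(2e^2)^kN^{-j}\Big(\frac\Delta r\Big)^{k-j}\Big(\frac{s\Delta}{(s-1)r}\Big)^a\leq\overline\rho(\tau).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{A5}
Condition \emph{(A5)} holds. Moreover, $\|L_{T,k}\|\leq2^{-k}$ for all $T\in\cT$ and $1\leq k\leq u$.
\end{lemma}

\begin{proof}
For $\tau\in\cS_k$, define the invariant function
\[ g_\tau(H)=\frac{\overline\rho(\tau)}{(N-u)_{k-j(\tau)}}\,\big|\{J\subseteq H:(H,J)\text{ has type }\tau\}\big|. \]
Put $Z_\tau=\Lambda_k(g_\tau)$ and $\alpha_T(\tau)=\rho_T(\tau)/\overline\rho(\tau)$, and let $\cS_k$ be empty for $k>u$. All trees in $\cT$ have the same value of $u$, so $Z_\tau$ does not depend on $T$. Lemma~\ref{spread} shows that $\alpha_T(\tau)\in[0,1]$. By (\ref{q}) we have $q_T=\sum_\tau\alpha_T(\tau)g_\tau$, and so
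\[ L_{T,k}=\sum_{\tau\in\cS_k}\alpha_T(\tau)Z_\tau. \]
Together with (\ref{expansion}), this is the representation required in (A5).

Since $k\leq u\leq N/4$, we have $(N-u)_{k-j}\geq(N/2)^{k-j}$. There are at most $2^k$ choices for $J$, and $g_\tau(H)=0$ unless $a(H)=a(\tau)$. Hence
\[ 0\leq g_\tau(H)\leq(8e^2)^kN^{-k}\theta^{a(H)}\leq60^kN^{-k}\theta^{a(H)}. \]
Lemma~\ref{small} and (\ref{types}) now give
\[ \sum_{\tau\in\cS_k}\|Z_\tau\|\leq\Big(13^4\cdot60\cdot11\cdot\sqrt{5/C}\Big)^k\leq2^{-k}, \]
using $C=10^{16}$. The bound on $\|L_{T,k}\|$ follows from the triangle inequality.
\end{proof}

With the high degrees under control, the second moment can be bounded one degree at a time.

\begin{lemma}\label{A4}
Condition \emph{(A4)} holds.
\end{lemma}

\begin{proof}
Fix $k$, and apply Lemma~\ref{leaves} to $p_T$. By Lemma~\ref{local}(a) we have $\widetilde p_T(H)=O(N^{-k})$. So, by (\ref{excess}), the leafless matchings which are not disjoint unions of cycles contribute $O(1/n)$ to the bound on $\|L_{T,k}\|^2$.

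Suppose that $B(H)$ is a disjoint union of cycles of lengths $2\ell_1,\ldots,2\ell_j$. For large $n$, each $H^I$ is the shape of a matching. In this matching, a cycle which contains no coordinate from $I$ is intact, and every other cycle has been broken into disjoint paths. The signs $(-1)^{|I'|}$ sum to $-1$ over the nonempty sets $I'$ of coordinates of one cycle. Therefore parts (b)--(d) of Lemma~\ref{local} imply that
\[ N^k\,\widetilde p_T(H)=\prod_{i=1}^j\big((1+\delta_{\ell_i}(T))-1\big)+O(1/n)=\prod_{i=1}^j\delta_{\ell_i}(T)+O(1/n). \]
By (\ref{lambda}), the number of $k$-matchings consisting of $m_\ell$ disjoint cycles of length $2\ell$, for each $\ell$, is $(1+O(1/n))N^k\prod_\ell\lambda_\ell^{m_\ell}/m_\ell!$. It follows that
\[ \|L_{T,k}\|^2\leq[x^k]\exp\bigg(\sum_{\ell\geq1}\lambda_\ell\,\delta_\ell(T)^2x^{2\ell}\bigg)+O(1/n), \]
uniformly in $T$. Use this for $k\leq K$, and use Lemma~\ref{A5} for $k>K$. Since the expansion (\ref{expansion}) is orthogonal,
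\[ \E L_T^2\leq\exp\bigg(\sum_{\ell\geq1}\lambda_\ell\,\delta_\ell(T)^2\bigg)+4^{-K}+O_K(1/n). \]
As $K$ is arbitrary, (A4) follows.
\end{proof}

\section{Proof of the main results}\label{s:proof}

We can now give the counting result. In its statement, $Y_T$ is the number of embeddings of $T$ in $\cG(n,r,s)$, and $X_\ell$ is the number of cycles of length $2\ell$ in the incidence graph of $\cG(n,r,s)$. When $s=2$, this is just the number of cycles of length $\ell$ in the graph.

\begin{thm}\label{count}
Let $s,\Delta\geq2$ and $r\geq C^s\Delta^2$ be fixed, and define $\lambda_\ell$, $\mu_T$ and $\delta_\ell(T)$ by \emph{(\ref{lambda})}, \emph{(\ref{mu})} and \emph{(\ref{delta})}. For each $\varepsilon\in(0,1)$ there is $K_0$ such that the following holds for every fixed $K\geq K_0$ and all large $n\in\mathcal{I}_{r,s}$. With probability at least $1-\varepsilon$, every $T\in\cT(n,\Delta,s)$ satisfies
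\[ 1-\varepsilon\ \leq\ \frac{Y_T}{\mu_T\prod_{\ell=1}^K\big(1+\delta_\ell(T)\big)^{X_\ell}e^{-\lambda_\ell\delta_\ell(T)}}\ \leq\ 1+\varepsilon. \]
\end{thm}

\begin{proof}
In the configuration model, (A1) holds by Lemma~\ref{moments}, (A2) and (A3) hold by Corollary~\ref{A2A3}, (A4) holds by Lemma~\ref{A4} and (A5) holds by Lemma~\ref{A5}. Apply Theorem~\ref{ssc} with $\varepsilon e^{-\lambda_1-\lambda_2}/2$ in place of $\varepsilon$. By (\ref{simple}), the probability of failure conditioned on simplicity is at most $\varepsilon$ for large $n$. When $\cF$ is simple, the variables $Y_T$ and $X_\ell$ agree with those in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The denominator in Theorem~\ref{count} is positive, since $|\delta_\ell(T)|\leq\frac12$. So for each $\varepsilon\in(0,1)$ and all large $n$, with probability at least $1-\varepsilon$ we have $Y_T>0$ for every $T\in\cT$.
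\end{proof}

\begin{remark}
The numbers $\delta_\ell(T)$ can be compared with known values when $T$ is a loose Hamilton path. If $s=2$ then $\psi_m(T)\to2(r-1)^{-m}$ for $m\geq1$, and so $\delta_\ell(T)\to((-1)^\ell-1)/(r-1)^\ell$. This is the value for Hamilton cycles in~\cite{janson}. For general $s$,
\[ -\lambda_1\delta_1(T)=\lambda_1\psi_1(T)\longrightarrow\frac{(s-1)(rs-s-2)}{2(rs-r-s)}, \]
which is the exponent that appears for loose Hamilton cycles in~\cite[Corollary 2.3]{AGIR}.
\end{remark}

\appendix

\section{Conditioning for a family of random variables}\label{s:appendix}

Here we prove Theorem~\ref{ssc}. The first step is the usual conditioning argument of~\cite{RW92,janson}. The other steps reduce the whole family to a bounded number of its members.

\medskip\noindent{\bf Step 1: a single variable.}
Fix $K$ and write $X=(X_1,\ldots,X_K)$. Let $\pi$ be the law of $K$ independent Poisson variables with means $\lambda_1,\ldots,\lambda_K$, and let $W_K(T,x)$ be the value of (\ref{W}) when $X=x$. By (A1), (A2) and the method of moments, for each fixed $x$,
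\[ \Pr(X=x)=\pi(x)+o(1),\qquad\E\big(L_T\one[X=x]\big)=\pi(x)W_K(T,x)+o(1). \]
The second estimate is uniform in $T$, because any sequence of indices $T$ has a subsequence along which $\delta_1(T),\ldots,\delta_K(T)$ converge. Hence, for any fixed finite set $R$,
\[ \E\big(L_T-W_K(T)\one[X\in R]\big)^2=\E L_T^2-\sum_{x\in R}\pi(x)W_K(T,x)^2+o(1). \]
The sum over all $x$ equals $\exp(\sum_{\ell\leq K}\lambda_\ell\delta_\ell(T)^2)$, and it converges uniformly in $T$ since $|\delta_\ell(T)|\leq\frac12$. By (A3), this value is within $4^{-K}$ of the exponential in (A4). Applying Markov's inequality and letting $R$ increase, we conclude that for each $\xi>0$,
\begin{equation}\label{single}
\limsup_{n\to\infty}\,\max_T\,\Pr\big(|L_T-W_K(T)|>\xi\big)\leq4^{-K}/\xi^2.
\end{equation}

\medskip\noindent{\bf Step 2: bounds on the products.}
Put $U_\ell=\eta_\ell|X_\ell-\lambda_\ell|+2\eta_\ell^2X_\ell$. By (A1) and (A3),
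\[ \limsup_{n\to\infty}\E U_\ell\leq\eta_\ell\sqrt{\lambda_\ell}+2\eta_\ell^2\lambda_\ell\leq2^{1-\ell}. \]
On $[-\eta_\ell,\eta_\ell]$, the derivative of $\delta\mapsto X_\ell\ln(1+\delta)-\lambda_\ell\delta$ has modulus at most $U_\ell/\eta_\ell$. So for all $T$ and $T'$,
\begin{equation}\label{logW}
|\ln W_K(T)|\leq U:=\sum_{\ell\leq K}U_\ell,\qquad
\Big|\ln\frac{W_K(T)}{W_K(T')}\Big|\leq\sum_{\ell\leq K}\frac{|\delta_\ell(T)-\delta_\ell(T')|}{\eta_\ell}\,U_\ell.
\end{equation}

\medskip\noindent{\bf Step 3: a bounded number of classes.}
Fix a positive integer $m\leq K$. Partition $\cT$ into classes so that any $T$ and $T'$ in the same class satisfy
\[ |\alpha_T(\tau)-\alpha_{T'}(\tau)|\leq2^{-m}\quad(\tau\in\cS_1\cup\cdots\cup\cS_m),\qquad
|\delta_\ell(T)-\delta_\ell(T')|\leq2^{-m}\eta_\ell\quad(\ell\leq m). \]
This can be done with at most $c_m$ classes, where $c_m$ does not depend on $n$ or $K$. For $T$ and $T'$ in the same class, (A5) and (\ref{logW}) give
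\begin{align*}
|L_T-L_{T'}|&\leq V:=2^{-m}\sum_{k\leq m}\sum_{\tau\in\cS_k}|Z_\tau|+\sum_{k>m}\sum_{\tau\in\cS_k}|Z_\tau|,\\
\Big|\ln\frac{W_K(T)}{W_K(T')}\Big|&\leq V':=2^{-m}\sum_{\ell\leq m}U_\ell+2\sum_{m<\ell\leq K}U_\ell.
\end{align*}
The variables $U$, $V$ and $V'$ do not depend on $T$ or $T'$. They satisfy $\E U\leq2+o(1)$, $\E V\leq2\cdot2^{-m}$ and $\E V'\leq6\cdot2^{-m}+o(1)$.

\medskip\noindent{\bf Step 4: choice of constants.}
Given $\varepsilon$, put $\xi=\frac{\varepsilon}{10}e^{-10/\varepsilon}$. Choose $m$ with $6\cdot2^{-m}/\xi\leq\varepsilon/5$, and then choose $K_0\geq m$ with $c_m4^{-K_0}/\xi^2\leq\varepsilon/5$. Fix $K\geq K_0$, and select one representative from each class. By Markov's inequality and (\ref{single}), with probability at least $1-4\varepsilon/5-o(1)$ we have
\[ U\leq10/\varepsilon,\qquad V\leq\xi,\qquad V'\leq\xi,\qquad
|L_{T'}-W_K(T')|\leq\xi\ \text{ for every representative $T'$}. \]
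Suppose that these inequalities hold. Let $T\in\cT$ be arbitrary, with representative $T'$. By (\ref{logW}), $W_K(T')\geq e^{-10/\varepsilon}$, and so
\[ |L_T-W_K(T')|\leq2\xi\leq\tfrac{\varepsilon}{5}\,W_K(T'). \]
Also $W_K(T')/W_K(T)$ lies between $e^{-\varepsilon/10}$ and $e^{\varepsilon/10}$. Therefore $|L_T/W_K(T)-1|\leq\varepsilon$, as required. \qed

\end{document}
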